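\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cl}{\mathfrak{c}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\hgt}{ht}
\allowdisplaybreaks

\title{Vinogradov's theorem for primes with a missing digit in every base $g\ge 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
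Let $g\ge 7$ and let $b$ be a digit in base $g$. We obtain an asymptotic formula for the number of ways to write a large odd integer as a sum of three primes in which the digit $b$ does not occur. In particular such a representation always exists. This covers the decimal system, and the threshold $7$ is best possible.
\end{abstract}

\maketitle

\section{Introduction}

Leng and Sawhney \cite{LS} showed that Vinogradov's three primes theorem remains true when the primes are required to omit a given digit, provided that the base $g$ is large enough. Their conservative estimate for the base is $g\ge 2^{100000}$, and they did not expect their method to reach bases of moderate size. We determine the optimal threshold.

\begin{theorem}\label{thm:main}
Let $g\ge 7$, $b\in\{0,\ldots,g-1\}$ and $A\ge 1$. Write $\mc{S}_b$ for the set of positive integers whose base-$g$ expansion omits $b$. For odd $N$, with $p_1,p_2,p_3$ running over primes,
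\[\sum_{\substack{p_1+p_2+p_3=N\\ p_i\in\mc{S}_b}}\prod_{i=1}^3\log p_i=\big(1+O_{g,A}((\log N)^{-A})\big)\prod_{p\nmid g}\bigg(1-\frac{p\one_{p|N}-1}{(p-1)^3}\bigg)\bigg(\frac{g}{\varphi(g)}\bigg)^3\sum_{\substack{x_1+x_2+x_3=N\\ x_i\in\mc{S}_b,\ (x_i,g)=1}}1.\]
The right side is $\gg_g N^{5/3}$ for large $N$. Hence all large odd integers are sums of three primes from $\mc{S}_b$.
\end{theorem}

\begin{remark}
The last assertion is false for $g=6$. If $b=5$, then every prime of $\mc{S}_b$ above $3$ is $1$ modulo $6$, so a large $N\equiv 1\pmod 6$ has no representation unless $N-6$ is prime. The digit $b=g-1$ gives a similar obstruction for $g\le 4$. The only base for which we cannot decide whether the assertion holds for every $b$ is $g=5$. Our implied constants are ineffective because we use Siegel's theorem.
\end{remark}

Maynard found the order of magnitude of the number of primes missing a decimal digit \cite{May19}, and an asymptotic formula in large bases \cite{May22}. Karwatowski \cite{Kar} extended the former result to all $g\ge10$. More recently, Huang \cite{Hua} found arithmetic progressions among these primes for $g\ge 10$, and Sabuncu \cite{Sab} studied sums of two prime squares with a missing digit in large bases. We know of no earlier reduction of the base in the theorem of \cite{LS}. Our proof uses none of these results and needs no computer calculation.

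\subsection{Sketch of proof}
In \cite{LS}, Parseval's identity is used to replace $\Lambda$ by an approximant. This loses a power of $N$ which is acceptable only for large $g$. We avoid the loss in three steps.

First, we partition the solutions of $x+y+z=N$ in $\mc{S}_b$ into cells on which long blocks of digits are independent. Leng and Sawhney obtain independence by conditioning on every carry. We condition on only a small proportion of the digits, so that $z$ keeps nearly all of its entropy.

Second, we show that on each cell a correlation $\E f_1(x)f_2(y)h(z)$ has a power saving whenever $h$ has a power saving, however small, against all products of functions of the blocks. The argument uses the path trick and the swap norm, as in Bhangale, Khot, Liu and Minzer \cite{BKLM}; the swap norm is closely related to the product test of Harrow and Montanaro \cite{HM}. The bounds in \cite{BKLM} do not cover the exponentially small correlations which occur here, so we prove the form we need.

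Third, we obtain this power saving for $h=\Lambda-\Lambda^\#$, where $\Lambda^\#$ is the major arc part of $\Lambda$. In a Type II sum we remove the high and the low digits by two applications of Cauchy--Schwarz, following Mauduit and Rivat \cite{MR10,MR15}. This disposes of the frequencies which are minor on a middle window of digits. The other frequencies are treated with multiplicative characters, after cutting the Fourier transform into windows and applying the large sieve as in \cite{May19}. The method allows density $N^{-\kappa}$ for $\kappa<1/12$ when $g$ is a prime power, which is just enough for $g=7$.

The function $\Lambda^\#$ is a relative of the approximant of Green \cite{Gre} used in \cite{LS}. We replace it by a short sum of Ramanujan sums, one variable at a time, and the main term is then easy to compute.

\subsection{Notation}
Fix $g\ge7$ and $b$, and let $N$ be large. Let $\mc{D}=\{0,\ldots,g-1\}\setminus\{b\}$, and let $\mc{D}_j$ be the set of integers $\sum_{i<j}x_ig^i$ with all $x_i\in\mc{D}$. The $j$th base-$g$ digit of $x$ is $x_j$. Put
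\[\kappa_0=1/12\ \text{ if $g$ is a prime power},\qquad \kappa_0=1/18\ \text{ otherwise}.\]
A block length $J=J(g)$ will be chosen in Lemma~\ref{lem:replace}. Let $G=g^J$, and let $X=G^k=g^\ell$ be the largest power of $G$ not exceeding $Ne^{-\sqrt{\log N}}$. Implied multiplicative constants may depend on $g$ and $J$.

We write $Y\lesssim Z$ if $Y\ll_\eps X^\eps Z$ for every $\eps>0$, and call an error negligible if it is $O(X^{-100})$. The notation $m\sim M$ means $M\le m<2M$. As usual $e(\xi)=e^{2\pi i\xi}$, $\|\xi\|$ is the distance from $\xi$ to $\Z$, $[m,n]$ denotes a least common multiple when used as a number, and $c_q$ is the Ramanujan sum. For $F$ defined on an interval of $H$ integers we put $\wh F(\xi)=\E_yF(y)e(-y\xi)$ and $\|F\|_2^2=\E_y|F(y)|^2$. The large sieve states that
\begin{equation}\label{eq:sieve}
\sum_{\xi\in\mc{Z}}|\wh F(\xi)|^2\ll(1+Z/H)\|F\|_2^2\qquad\text{if $\mc{Z}$ is $1/Z$-separated modulo $1$.}
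\end{equation}

\section{Combinatorics of carries}\label{sec:carries}

A congruence $x+y\equiv a\pmod g$ has $g-1$ solutions in $\mc{D}^2$ if $a\equiv2b$, and $g-2$ solutions otherwise. So $x+y+z\equiv a$ has $\omega$ or $\omega+1$ solutions in $\mc{D}^3$, where $\omega=(g-1)(g-2)\ge g^{5/3}$. For a digit $a$ and a positive function $v$ on $\{0,1,2\}$, define
\[(\mc{L}_av)(c)=\sum_{\substack{x,y,z\in\mc{D},\ c'\\ x+y+z+c=a+gc'}}v(c'),\qquad \osc(v)=\frac{\max v}{\min v}-1.\]

\begin{lemma}\label{lem:osc}
We have $\osc(\mc{L}_av)\le\frac{3}{g-2}\osc(v)+\frac1\omega$.
\end{lemma}
\begin{proof}
Normalize so that $\min v=1$. Replacing $x$ by $x+c_1-c_2$ matches a term of $\mc{L}_av(c_1)$ with an equal term of $\mc{L}_av(c_2)$, unless $x+c_1-c_2\notin\mc{D}$. This happens for at most three values of $x$, so $m\le3(g-1)$ terms of the first sum are unmatched. At least $m-1$ terms of the second sum are unmatched. Thus $\mc{L}_av(c_1)-\mc{L}_av(c_2)\le1+m\osc(v)$, while $\mc{L}_av(c_2)\ge\omega$.
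\end{proof}

Let $r_3(n)$ count the triples in $\mc{S}_b^3$ with sum $n$. The next lemma corresponds to \cite[Lemmas~2.1 and~2.2]{LS}.

\begin{lemma}\label{lem:r3}
For large $n$ we have $r_3(n)\gg n^{5/3}$ and $r_3(n-1)\asymp r_3(n)$.
\end{lemma}
\begin{proof}
Let $\bar r(n)$ be the same count with $0$ allowed as a summand. Since $\mc{D}+\mc{D}$ contains $2,\ldots,2g-4$, the set $\mc{D}+\mc{D}+\mc{D}$ contains every integer from $2+\min\mc{D}$ to $2g-4+\max\mc{D}$. There are at least $3g-7\ge2g$ of these. We may also add $2g$, using second digits $2,0,0$ or $1,1,0$. So $\bar r(n)\ge1$ for $3\le n\le4g$, and the identity $n=(n_0+g)+g(\lfloor n/g\rfloor-1)$ extends this to all $n\ge3$. Iterating $\bar r(n)\ge\omega\min_c\bar r(\lfloor n/g\rfloor-c)$ gives $\bar r(n)\gg n^{5/3}$. Also $r_3(n)=\bar r(n)-O(n)$.

Now put $u_j(c)=r_3(\lfloor n/g^j\rfloor-c)$. The difference $u_j-\mc{L}_{n_j}u_{j+1}$ counts triples with an entry below $g$, so it is nonnegative and $O(n/g^j)$. It is at most $\min u_{j+1}$ when $n/g^j$ exceeds a large constant. Then $\osc(u_j)\le\frac35\osc(u_{j+1})+1$, and descending induction gives $\osc(u_0)\ll1$.
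\end{proof}

Let $\mc{T}$ be the set of $(x,y,z)\in\mc{S}_b^3$ with sum $N$ and $x,y,z\ge X$, and give $\mc{T}$ the uniform measure. For $0\le j\le\ell$, let $v_j(c)$ count the triples in $\mc{S}_b^3$ with sum $\lfloor N/g^j\rfloor-c$ and entries at least $X/g^j$. Then $v_j=\mc{L}_{N_j}v_{j+1}$, so the two lemmas give
\begin{equation}\label{eq:v}
\osc(v_j)\ll1,\qquad v_j(c)\gg(N/g^j)^{5/3}.
\end{equation}
In particular, given all digits below a position $j<\ell$, each triple in $\mc{D}^3$ with the correct sum modulo $g$ occurs in position $j$ with probability $\gg_g1$. These constants do not depend on $J$.

\begin{lemma}\label{lem:T}
We have $r_3(N)=(1+O(e^{-\sqrt{\log N}/2}))|\mc{T}|$. For odd $N$ we have $\mathbb{P}_{\mc{T}}((xyz,g)=1)\gg1$.
\end{lemma}
\begin{proof}
Let $a_j$ count the triples in $\mc{D}_j^3$ with sum $N$ modulo $g^j$. There are $O(a_jN/g^j)$ representations whose least entry has exactly $j\le\ell$ digits, whereas $|\mc{T}|\gg a_j(N/g^j)^{5/3}$. Summing over $j$ proves the first claim.

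For the second it suffices to write $N\equiv u_1+u_2+u_3\pmod g$ with units $u_i\ne b$. Modulo the radical $g'$ of $g$ there is a solution in units. If some prime $p\ge5$ divides $g$, the Cauchy--Davenport theorem lets us take all $u_i\not\equiv b\pmod p$, and any lift works. If $g/g'\ge3$, choose a lift $u_1\ne b$; at most two lifts of $u_2$ then lead to $u_2=b$ or $u_3=b$. Only $g=12$ remains. As $1+1+1\equiv5+5+5\pmod6$, we may assume $u_3\not\equiv b\pmod 6$, and we lift $u_1,u_2$ to digits other than $b$.
\end{proof}

Let $\mathsf{P}_{n,j}$ be the uniform distribution on the triples in $\mc{D}_j^3$ with $x+y+z\equiv n\pmod{g^j}$, and let $\nu_{n,j}$ be the law of $z$.

\begin{lemma}\label{lem:entropy}
There are $0<s\le1$ and $0<\kappa_1<\kappa_0$, depending only on $g$, such that $\sum_z\nu_{n,j}(z)^{1+s}\le g^{-s(1-\kappa_1)j}$ for all $n,j$.
\end{lemma}
\begin{proof}
The number of ways to complete the lower digits of a triple, as a function of the carry, is obtained from the constant $1$ by applying operators $\mc{L}_a$. By Lemma~\ref{lem:osc} its oscillation is at most $1/((g-1)(g-5))\le1/12$. So, given the lower digits of $x,y,z$, the next digit of $z$ has a law $p$ on $\mc{D}$ proportional to weights $w\ge1$, of which one is at most $\frac{13}{12}\cdot\frac65=\frac{13}{10}$ and the others are at most $\frac{13}{12}$. With $m=25/24$ and averages over $\mc{D}$,
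\begin{align*}
\log(g-1)+\sum p\log p&=\frac{\E\,w\log(w/\E w)}{\E w}\le\E\big(w\log(w/m)-w+m\big)\\
&\le\tfrac12\E(w-m)^2\le\tfrac12\Big(\tfrac16\big(\tfrac{31}{120}\big)^2+\tfrac56\big(\tfrac1{24}\big)^2\Big)<0.0063.
\end{align*}
Put $\kappa_1=(\log\frac g{g-1}+0.007)/\log g$. This is below $0.0829$ for $g\ge7$ and below $0.049$ for $g\ge10$, so $\kappa_1<\kappa_0$. Expanding at $s=0$ gives $\sum p^{1+s}\le g^{-s(1-\kappa_1)}$ for a small $s$, uniformly in $p$. By convexity this persists if we condition only on the lower digits of $z$. Now sum over one digit at a time.
\end{proof}

Divide the positions below $\ell$ into $k$ consecutive blocks of length $J$.

\begin{lemma}\label{lem:cells}
There is a partition of $\mc{T}$ into cells, each equipped with integers $n^{(i)}$ and $0\le J_i<J$ for $0\le i<k$, with the following properties. Let $x^{(i)},y^{(i)},z^{(i)}$ be the integers formed by the lowest $J_i$ digits of block $i$.
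\begin{enumerate}
\item On a cell, the triples $(x^{(i)},y^{(i)},z^{(i)})$ are independent with laws $\mathsf{P}_{n^{(i)},J_i}$. All other digits of $x$ and $z$ are constant, and $y$ is a function of the pairs $(y^{(i)},x^{(i)}+y^{(i)}+z^{(i)})$.
\item If $\eta>0$ and $J$ is large in terms of $\eta$ and $g$, the cells with $\sum J_i<(1-\eta)kJ$ have total probability at most $2^{-k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c_j$ be the carry into position $j$, and let $m_j=y_j+c_j$. Call $j$ good if $m_j,m_j-1,m_j-2\in\mc{D}$. Since $\mc{D}$ contains three consecutive digits and any $y_j\in\mc{D}$ can occur, $j$ is good with probability at least some $p=p(g)>0$, whatever the lower digits are.

To define the cells, record all digits in positions at least $\ell$. In a block with no good position, record all digits and put $J_i=0$. In any other block record the highest good position $j$, the numbers $x_j,z_j,m_j$, and all digits of the block above $j$. Let $J_i$ be the number of positions of the block below $j$.

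Since $x_j+z_j+m_j=N_j+gc_{j+1}$, the recorded data determine the carry into each block. The $J_i$ lowest digits are subject only to a congruence modulo $g^{J_i}$, because each of the three possible carries $c_j$ is absorbed by the digit $y_j=m_j-c_j\in\mc{D}$. This proves (1). The top $J-1-J_i$ positions of block $i$ are not good, so the probability in (2) is at most $J^k(1-p)^{(\eta J-1)k}$.
\end{proof}

\section{An inverse theorem for product distributions}

\begin{definition}
A finitely supported distribution of triples $(x,y,z)$ is \emph{linked} if any two values of $z$ occur with a common value of $x$, and the graph joining values of $z$ which occur with a common value of $y$ is connected.
\end{definition}

\begin{lemma}\label{lem:linked}
Under $\mathsf{P}_{n,j}$, the law of $(x,(y,x+y+z),z)$ is linked.
\end{lemma}
\begin{proof}
Given $z,z'\in\mc{D}_j$, choose a common $x$ digit by digit from the bottom; at most three values are excluded at each step. Next suppose that $z'$ is obtained from $z$ by increasing one digit by $1$ or $2$. Excluding at most five values at each step, we find a triple $(x,y,z)$ in the support with $x+z-z'\in\mc{D}_j$. So $z$ and $z'$ are adjacent, and such moves connect $\mc{D}_j$.
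\end{proof}

Given probability measures $\nu_1,\ldots,\nu_k$ on finite sets and $h\in\mc{H}=\bigotimes_jL^2(\nu_j)$, let
\[\lambda(h)=\sup\big\{|\langle h,u_1\otimes\cdots\otimes u_k\rangle|:\|u_j\|_{L^2(\nu_j)}\le1\big\}.\]

\begin{proposition}\label{prop:inverse}
For each finite family of linked distributions there is a constant $C$ with the following property. Let $(x,y,z)$ be drawn from a product of $k$ members of the family, whose third marginals are $\nu_1,\ldots,\nu_k$. If $|f_1|,|f_2|,|h|\le1$, then
\[|\E f_1(x)f_2(y)h(z)|^C\le4^k\lambda(h).\]
\end{proposition}

The point is that the number $4$ does not depend on the family. For $I\subseteq\{1,\ldots,k\}$, let $\Pi_I$ be the projection on $\mc{H}\otimes\mc{H}$ which symmetrizes the two copies of coordinate $j$ for each $j\in I$. Put $p_I=\|\Pi_I(h\otimes h)\|^2$.

\begin{lemma}\label{lem:swap}
Suppose that $\|h\|\le1$ and that each $\nu_j$ has at most $s$ atoms. There is $a=a(s)\ge1$ such that $p_I^a\le2^ks^{k-|I|}\lambda(h)$ for all $I$.
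\end{lemma}
\begin{proof}
Choose $m\ge2$ with $2(2m+1)^s\le2^{4m}$. On $\mc{H}^{\otimes2m}$, let $P_1$ apply $\Pi_I$ to the pairs of copies $(1,2),(3,4),\ldots$, and let $P_2$ apply it to the pairs $(2,3),\ldots,(2m,1)$. Put $v=h^{\otimes2m}$, and regard $F=\Pi_I(h\otimes h)$ as a symmetric kernel. Then
\[\langle P_1v,P_2v\rangle=\operatorname{tr}(FF^*)^m\ge\|F\|_{\mathrm{op}}^{2m}\ge|\langle F,h\otimes h\rangle|^{2m}=p_I^{2m}.\]
So $\langle P_1P_2P_1v,v\rangle\ge p_I^{4m}$, and Jensen's inequality gives $\langle(P_1P_2P_1)^av,v\rangle\ge p_I^{4ma}$ for all integers $a\ge1$.

Write $(P_1P_2P_1)^a=\bigotimes_jE_j$, with $E_j$ acting on $L^2(\nu_j)^{\otimes2m}$. Let $\|E\|_*$ be the least $\sum|c_i|$ over expansions $E=\sum c_i\langle\,\cdot\,,w_i\rangle w_i'$ in which $w_i,w_i'$ are tensor products of $2m$ unit vectors. Expanding every $E_j$ gives
\[p_I^{4ma}\le\lambda(h)^{4m}\prod_j\|E_j\|_*.\]
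For $j\notin I$, $E_j$ is the identity and $\|E_j\|_*\le s^{2m}$. For $j\in I$, $E_j$ tends as $a\to\infty$ to the projection onto the symmetric tensors, because adjacent transpositions generate the symmetric group. By Schur's lemma this projection equals its rank times the average of $\langle\,\cdot\,,u^{\otimes2m}\rangle u^{\otimes2m}$ over unit vectors $u$. The rank is at most $(2m+1)^s$. Hence $\|E_j\|_*\le2^{4m}$ for a large $a=a(s)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Take $s$ and $a$ as in Lemma~\ref{lem:swap}, and choose $\eta>0$ with $((1+\eta)(1+s\eta))^a\le2$. Put $\delta=|\E f_1(x)f_2(y)h(z)|$.

Consider the following stationary reversible walk. Given $z_{i-1}$, sample $(x_i,y_i)$ conditionally on $z=z_{i-1}$, and then sample $(x_i',z_i)$ conditionally on $y=y_i$. Run it for $n$ steps, and let $\mathbf{x}$ be the sequence of labels $x_i,x_i'$. If $Th(y)=\E[f_1(x)h(z)\mid y]$, then
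\[\delta^{2n}\le\|Th\|^{2n}\le\langle(T^*T)^nh,h\rangle=\E\,h(z_0)\ol{h(z_n)}\prod_if_1(x_i)\ol{f_1(x_i')}.\]
Let $(w_0,w_n)$ be a conditionally independent copy of $(z_0,z_n)$ given $\mathbf{x}$. By Cauchy--Schwarz,
\[\delta^{4n}\le\E\,h(z_0)h(w_n)\ol{h(w_0)h(z_n)}=\langle U(h\otimes h),h\otimes h\rangle_{L^2(\varpi)}.\]
Here $\varpi$ is the law of $(z_0,w_n)$, and $U$ is the Markov operator from $(z_0,w_n)$ to $(w_0,z_n)$. Exchanging the two walks shows that $U$ is self-adjoint. Combining this with time reversal shows that $\varpi$ is symmetric. Both are products over the coordinates, say of $U_j$ and $\varpi_j$.

We claim that $\varpi_j\to\nu_j\otimes\nu_j$ as $n\to\infty$. In one coordinate,
\[\varpi_j(u,u')=\E\big[\mathbb{P}(z_0=u\mid\mathbf{x})\,\mathbb{P}(z_n=u'\mid\mathbf{x})\big].\]
By martingale convergence the first factor is approximated in $L^2$, uniformly in large $n$, by a function of boundedly many initial steps. By reversal the second is approximated by a function of boundedly many final steps. These are asymptotically independent, since the walk is irreducible and aperiodic. This proves the claim. Fix $n$ such that $0<\varpi_j\le(1+\eta)\nu_j\otimes\nu_j$, and such that any two values of $z$ are joined by a walk of length $n$, throughout the family.

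Taking the two walks to be equal shows that $U_j$ can stay at any pair $(u,u')$. Taking them to be constant at $u$ and $u'$, with a common label, shows that $U_j$ can move from $(u,u')$ to $(u',u)$. So the powers of $U_j$ converge to a projection onto a space of symmetric functions. For a large fixed $i$ we therefore have $0\preceq U_j^{2i}\preceq\Pi+\eta\,\mathrm{Id}$ on $L^2(\varpi_j)$, where $\Pi$ is symmetrization. Such inequalities tensorize, so
\[\delta^{8ni}\le\sum_I\eta^{k-|I|}\|\Pi_I(h\otimes h)\|_{L^2(\varpi)}^2\le(1+\eta)^k\sum_I\eta^{k-|I|}p_I\le(1+\eta)^k(1+s\eta)^k(2^k\lambda(h))^{1/a}.\]
We may take $C=8nia$.
\end{proof}

\section{Major arc approximant of the primes and zero-density estimates}

Write the denominator of a rational number $\zeta$ as $qd$, where $(q,g)=1$ and $d$ divides a power of $g$. We say that $\zeta$ has \emph{type} $(q,D)$, where $D=[d,g]$, and \emph{height} $\hgt(\zeta)=qd^{1/2}$.

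Fix a smooth even function $\phi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported on $[-2,2]$. Let $Q_0$ be a power of $2$ and $B_0$ a power of $g$, both $\asymp X^{1/200}$. Let $\mc{Z}_0$ be the set of rationals whose type satisfies $q\le Q_0$ and $D\mid B_0$. Define
\[\psi_0(\xi)=\sum_{\zeta\in\mc{Z}_0}\phi\Big(\frac{X(\xi-\zeta)}{Q_0}\Big),\qquad K(y)=\int_0^1\psi_0(\xi)e(y\xi)\,d\xi,\qquad\Lambda^\#=\Lambda*K.\]
The terms of $\psi_0$ have disjoint supports. Every $\zeta\notin\mc{Z}_0$ has denominator $\gg X^{c_0}$, where $c_0=1/(200\log_2g)$.

We use two results on zeros $\beta+i\gamma$ of Dirichlet $L$-functions. First, the primitive characters of conductor at most $Q$ have in total
\begin{equation}\label{eq:density}
O\big((Q^2T)^{3(1-\alpha)}(\log QT)^{14}\big)
\end{equation}
zeros with $\beta\ge\alpha\ge1/2$ and $|\gamma|\le T$ \cite[Theorem~12.2]{Mon}. Second, if the conductor $q$ has radical $q'$ and $\mc{L}=\log q(|\gamma|+3)$, then
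\begin{equation}\label{eq:region}
1-\beta\gg\big(\log q'+(\mc{L}\log2\mc{L})^{3/4}\big)^{-1},
\end{equation}
except possibly for a real zero of a real character. This is \cite[Theorem~2]{Iwa}; for $q=1$ it follows from the Vinogradov--Korobov region.

In this section $\chi$ runs over the products $\chi_0\chi_1$, where $\chi_0$ is a character modulo $B_0$ and $\chi_1$ is primitive of conductor $r\le Q_0$ with $(r,g)=1$. Let $\one_\chi$ indicate that $\chi$ is principal, and put
\[\Theta(y)=\int_{\mathbf{R}}\phi(X\beta/Q_0)e(y\beta)\,d\beta,\qquad a_\chi(x)=\sum_y\Lambda(y)\chi(y)\Theta(x-y),\qquad m_\chi=\sup_{X\le x\le N}|a_\chi(x)-\one_\chi|.\]

\begin{lemma}\label{lem:sharp}
For $X\le x\le N$ we have
\begin{equation}\label{eq:sharp}
\Lambda^\#(x)=\sum_\chi a_\chi(x)\ol{\chi}(x)\frac{gr}{\varphi(gr)}\sum_{\substack{s\le Q_0/r\\(s,gr)=1}}\frac{\mu(s)c_s(x)}{\varphi(s)}+O(X^{-1/2}).
\end{equation}
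Moreover $\sum_\chi m_\chi\ll(\log N)^{O(1)}$, and the part of this sum with $r\le(\log N)^A$ is $O_A(e^{-(\log N)^{1/6}})$. In particular $\Lambda^\#(x)\lesssim1$.
\end{lemma}
\begin{proof}
We have $K(y)=B_0\one_{B_0|y}\Theta(y)\sum_qc_q(y)$, summed over $q\le Q_0$ coprime to $g$. For $(y,q)=1$ one checks on prime powers that
\[c_q(x-y)=\sum_{\substack{rs=q\\(r,s)=1}}\frac r{\varphi(r)}\frac{\mu(s)c_s(x)}{\varphi(s)}\sum_{\substack{\chi_1\bmod r\\\text{primitive}}}\chi_1(y)\ol{\chi_1}(x).\]
Expanding the congruence modulo $B_0$ in characters gives \eqref{eq:sharp}. The error comes from prime powers $y$ not coprime to $gq$.

The explicit formula truncated at height $X^{1/10}$ (see \cite[\S5.9]{IK}) and partial summation give
\[m_\chi\ll\sum_{|\gamma|\le X^{1/10},\ \beta\ge1/2}X^{\beta-1}+X^{-1/20}.\]
There are $O(X^{3/200})$ characters, with distinct primitive parts of conductor $O(X^{1/100})$. If these zeros satisfy $\beta\le1-\sigma$ for some set of characters, then \eqref{eq:density} bounds the sum of $m_\chi$ over that set by $X^{-\sigma/2}(\log N)^{O(1)}+O(X^{-1/40})$. We may always take $\sigma=0$. For $r\le(\log N)^A$, \eqref{eq:region} permits $\sigma\gg_A(\log N)^{-4/5}$. Here a real character has conductor at most $8gr$, so Siegel's theorem excludes the exception. Finally, the sum over $s$ in \eqref{eq:sharp} is $O(\log N)$ times the number of divisors of $x$.
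\end{proof}

\begin{lemma}\label{lem:window}
Let $\mc{Z}\subset\mathbf{Q}/\Z$ be $1/Z$-separated and permuted by multiplication by $g$, where $1\le Z\le4Q_0^2$. Choose $j$ with $g^j\asymp Z$. Let $f_1,f_2,f_3$ and $\lambda_\zeta$ be bounded by $1$, and suppose that $f_3$ does not depend on the $2j$ digits starting at position $\log_gB_0$. Then
\[\E_{\mc{T}}f_1(x)f_2(y)f_3(z)\sum_{\zeta\in\mc{Z}}\lambda_\zeta e(\zeta z)\ll Z^{1/3}.\]
\end{lemma}
\begin{proof}
Fix the digits of $x,y,z$ outside this window. By \eqref{eq:v} there are $O(\omega^{-2j}|\mc{T}|)$ ways to do so. The remaining sum is over the triples in $\mc{D}_{2j}^3$ with a given sum. By Parseval's identity in two of the variables, it is at most
\[(g-1)^{2j}\sup_\xi\sum_{\zeta\in\mc{Z}}\Big|\sum_{z\in\mc{D}_j}e((\xi+\zeta)z)\Big|\,\Big|\sum_{z\in\mc{D}_j}e(g^j(\xi+\zeta)z)\Big|.\]
Cauchy--Schwarz and \eqref{eq:sieve} bound this by $O((g-1)^{3j}g^j)$. Finally $g(g-1)/(g-2)^2\le42/25<g^{1/3}$.
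\end{proof}

We can now pass to the much simpler function
\[\Lambda_P(x)=\frac g{\varphi(g)}\one_{(x,g)=1}\sum_{\substack{s\le P\\(s,g)=1}}\frac{\mu(s)c_s(x)}{\varphi(s)},\qquad\text{which is }O(P).\]

\begin{lemma}\label{lem:flat}
If $|f_1|,|f_2|\le1$ and $1\le P\le(\log N)^A$, then
\[\E_{\mc{T}}f_1(x)f_2(y)(\Lambda^\#-\Lambda_P)(z)\ll_AP^{-1/6}(\log N)^{O(1)},\]
where the exponent of $\log N$ is absolute.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sharp}, the terms of \eqref{eq:sharp} with $r,s\le P$ give $\Lambda_P$ up to an acceptable error. Group the other terms according to $\chi$ and a dyadic range $s\sim S$, and put $Z=4rS^2\ge P$. In such a group, $\ol{\chi_1}(z)\frac{gr}{\varphi(gr)}\sum_s\mu(s)c_s(z)/\varphi(s)$ is a combination of phases $e(\zeta z)$ with coefficients $O(Z^{-1/2}\log N)$. The frequencies are the fractions with denominators $rs$, and they satisfy the hypotheses of Lemma~\ref{lem:window}. Setting the digits of $z$ in the window to zero does not change $\chi_0(z)$, and changes $a_\chi(z)$ by $O(X^{-9/10})$. So the group contributes $O((m_\chi+\one_\chi)P^{-1/6}\log N+X^{-1/2})$. Now sum over $\chi$ and $S$.
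\end{proof}

\section{Proof of Theorem~\ref{thm:main} given Proposition~\ref{prop:key}}

\begin{definition}
A function $f$ on $\Z$ is \emph{$\kappa$-admissible} if, for some integer $1\le t\le N/X$, it is supported on $[tX,(t+1)X)$ and
\[f\Big(tX+\sum_{i<k}y_iG^i\Big)=\prod_{i<k}f^{(i)}(y_i)\quad(0\le y_i<G),\qquad \E|f^{(i)}|\le1,\quad\E|f^{(i)}|^2\le G^\kappa.\]
\end{definition}

The following estimate is proved in Section~\ref{sec:key}.

\begin{proposition}\label{prop:key}
For $0<\kappa<\kappa_0$ there is $c_1=c_1(g,\kappa)>0$, independent of $J$, such that every $\kappa$-admissible $f$ satisfies
\[\sum_x(\Lambda-\Lambda^\#)(x)f(x)\ll X^{1-c_1}.\]
\end{proposition}

\begin{lemma}\label{lem:replace}
For a suitable $J=J(g)$ there is $c_2>0$ such that $\E_{\mc{T}}f_1(x)f_2(y)(\Lambda-\Lambda^\#)(z)\ll X^{-c_2}$ whenever $|f_1|,|f_2|\le1$.
\end{lemma}
\begin{proof}
Take $s$ and $\kappa_1$ from Lemma~\ref{lem:entropy}. Choose $\sigma>0$ with $\kappa=\kappa_1+2\sigma<\kappa_0$, and put $\eta=c_1(g,\kappa)/4$. None of these depends on $J$. By Lemma~\ref{lem:cells} it suffices to bound the average on one cell with $\sum J_i\ge(1-\eta)kJ$. Put $h=\Lambda-\Lambda^\#$, so that $h\lesssim1$. By Lemma~\ref{lem:linked} and Proposition~\ref{prop:inverse}, this average is $\lesssim(4^k\lambda(h))^{1/C}$, where $C=C(g,J)$.

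To bound $\lambda(h)$, let $\nu_i$ be the law of $z^{(i)}$ and let $\|u_i\|_{L^2(\nu_i)}\le1$. Regard $a_i=\nu_iu_i$ as a function of the $i$th base-$G$ digit of $z$, which vanishes unless the recorded digits are correct. We must bound $\sum_zh(z)\prod_ia_i$. Write $a_i=a_i'+a_i''$, where $a_i'$ is the restriction of $a_i$ to the set on which
\[\nu_i\le g^{-(1-\kappa_1)J_i}G^\sigma\quad\text{and}\quad|u_i|\le G^\sigma.\]
By Lemma~\ref{lem:entropy} and Markov's inequality, the complement has $\nu_i$-measure at most $2G^{-s\sigma}$. So $\sum|a_i''|\le G^{-s\sigma/3}$ for large $J$, while $\sum|a_i'|\le1$.

Expand the product, and let $I$ be the set of blocks in which $a_i''$ is chosen. If $|I|>\eta k$, the term is $\lesssim X^{-\eta s\sigma/3}$. Otherwise we use that $\prod_{i\notin I}g^{J_i}a_i'\prod_{i\in I}a_i''$ is $\kappa$-admissible and that $\prod_{i\notin I}g^{J_i}\ge X^{1-2\eta}$. By Proposition~\ref{prop:key} the term is $O(X^{-c_1/2})$. Thus
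\[4^k\lambda(h)\lesssim8^k\big(X^{-\eta s\sigma/3}+X^{-c_1/2}\big).\]
Since $8^k=X^{\log8/\log G}$, this saves a power of $X$ once $J$ is large.
\end{proof}

Let $\mathfrak{S}$ be the product over $p\nmid g$ in Theorem~\ref{thm:main}. For odd $N$ we have $\mathfrak{S}\asymp1$.

\begin{lemma}\label{lem:main-term}
If $1\le P_1\le P_2\le P_3\le(\log N)^A$, then
\[\E_{\mc{T}}\Lambda_{P_1}(x)\Lambda_{P_2}(y)\Lambda_{P_3}(z)=\mathfrak{S}\,(g/\varphi(g))^3\,\mathbb{P}_{\mc{T}}((xyz,g)=1)+O_A(P_1^{-1/2}).\]
\end{lemma}
\begin{proof}
Expanding the Ramanujan sums produces the averages $\E_{\mc{T}}\one_{(xyz,g)=1}e(\zeta_1x+\zeta_2y+\zeta_3z)$. The terms with $\zeta_1=\zeta_2=\zeta_3$ give the main term, with $\mathfrak{S}$ replaced by
\[\sum_{s\le P_1,\ (s,g)=1}\frac{\mu(s)c_s(N)}{\varphi(s)^3}=\mathfrak{S}+O(P_1^{-1/2}).\]
In any other term we may assume by symmetry that $\zeta=\zeta_1-\zeta_2\ne0$. Let $v_j'(c)$ be the sum of $e(g^j(\zeta_1x+\zeta_2y+\zeta_3z))$ over the triples counted by $v_j(c)$, and put $\rho_j=\max_c|v_j'(c)|/v_j(c)$. The average has modulus at most $\rho_1$.

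For every residue of the sum modulo $g$, there are two triples in $\mc{D}^3$ of the form $(x,y,z)$ and $(x+1,y-1,z)$. They produce the same carry, so \eqref{eq:v} gives $\rho_j\le(1-c\|g^j\zeta\|^2)\rho_{j+1}$ for some $c=c(g)>0$. The denominator of $\zeta$ is at most $P_3^2$ and coprime to $g$. Hence $\|g^j\zeta\|\ge1/(2g)$ for at least one $j$ in each run of $O(\log 2P_3)$ positions. Thus $\rho_1\ll_Ae^{-\sqrt{\log N}}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $P_1=(\log N)^{A'}$ with $A'$ large in terms of $A$, and put $P_2=P_1^7$ and $P_3=P_1^{49}$. In $\E_{\mc{T}}\Lambda(x)\Lambda(y)\Lambda(z)$, replace the factors in turn by $\Lambda_{P_1}$, $\Lambda_{P_2}$ and $\Lambda_{P_3}$. By symmetry and Lemmas~\ref{lem:flat} and~\ref{lem:replace}, the error is
\[\ll\big(P_1^{-1/6}+P_1P_2^{-1/6}+P_1P_2P_3^{-1/6}\big)(\log N)^{O(1)}\ll(\log N)^{-A}.\]
Now apply Lemmas~\ref{lem:main-term} and~\ref{lem:T}. Proper prime powers contribute $\lesssim N^{3/2}$ to the unnormalized sum, which is acceptable by Lemma~\ref{lem:r3}.
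\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:key}

If $Y\le Y'\le X$ are powers of $G$, the \emph{factor of $f$ on $[Y,Y')$} is the product of the $f^{(i)}$ with $Y\le G^i<Y'$, viewed as a function on $[0,Y'/Y)$. When we cut $f$ into consecutive factors, we place the last one on $[tX/Y,(t+1)X/Y)$ instead. A factor $F$ contributes $\wh F(Y\xi)$ to the product formula for $\wh f(\xi)$. It satisfies $\E|F|\le1$ and $\|F\|_2^2\le(Y'/Y)^\kappa$.

For a multiplier $\psi$, put $f_\psi(x)=X\int_0^1\wh f(\xi)\psi(\xi)e(x\xi)\,d\xi$. Since $K$ is even, we must bound $\sum_x\Lambda(x)f_{1-\psi_0}(x)$. The function $f_{1-\psi_0}$ decays rapidly outside $[tX/2,3tX]$, so we may insert a smooth cutoff to $x\asymp tX$. We may also discard the $O(\log X)$ prime powers not coprime to $g$, as $f_{1-\psi_0}\ll X^{3/4}$.

Apply Vaughan's identity \cite[\S13.4]{IK} with both parameters equal to $X^{1/3}$. In the linear terms we remove the coprimality condition by M\"obius inversion, and in the bilinear terms we remove the cutoff by Mellin inversion. It then suffices to save a power of $X$, with exponent independent of $J$, in sums of the two forms
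\[\sum_xW(x/X)f_{1-\psi_0}(x)\sum_{\substack{m|x\\ m\ll X^{1/3}}}\alpha_m\qquad\text{and}\qquad\mc{B}(f_{1-\psi_0}),\quad\text{where }\ \mc{B}(F)=\sum_{m\sim M}\sum_{n\sim L}\alpha_m\beta_nF(mn).\]
Here $\alpha_m,\beta_n\lesssim1$, and $W$ is supported on $[t/4,4t]$ with every derivative $\lesssim1$. In the second sum the coefficients are supported on integers coprime to $g$, and
\[X^{1/3}\ll L\le M,\qquad ML\asymp tX.\]
We fix an even Schwartz function $w\ge0$, with $w\ge1$ on $[-4,4]$, whose Fourier transform is supported on $[-1,1]$. Throughout, $\eps>0$ is arbitrarily small.

\subsection{Type I sums}
Detect $m\mid x$ with additive characters. A fraction $\zeta$ with denominator $r$ receives a coefficient $\lesssim1/r$. The sum over $x$ restricts the frequency to within $X^{\eps-1}$ of $\zeta$, and there $1-\psi_0$ vanishes if $\zeta\in\mc{Z}_0$. So it suffices to bound
\[\frac XQ\sum_{r\sim Q}\sum_{\substack{a\bmod r\\(a,r)=1}}|\wh f(a/r+\beta)|,\qquad X^{c_0}\ll Q\ll X^{1/3},\]
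uniformly in $\beta$. Let $F_1,F_2$ be the factors on $[1,Y)$ and $[Y,YY')$, where $Y\asymp Q^2$, $Y'\asymp Q$ and $YY'\le X$. By \eqref{eq:sieve}, $\sum|\wh F_1(a/r+\beta)|^2\ll Q^{2\kappa}$. Applying \eqref{eq:sieve} for each $r$ separately gives
\[\sum|\wh F_2(Y(a/r+\beta))|^2\ll Q^\kappa\sum_{r\sim Q}(r,Y)\lesssim Q^{1+\kappa}.\]
By Cauchy--Schwarz the Type I sum is $\lesssim XQ^{-1/2+3\kappa/2}$, as required.

\subsection{Type II sums: frequencies which are minor on a window}
Fix $\rho$ with $\max(\kappa,1/20)<\rho<\kappa_0$. Choose parameters
\[R=X^\rho,\qquad B\asymp X^{1/3},\qquad S=M/B,\qquad H\asymp RS,\]
where $B$ and $H$ are powers of $G$. Then $R^4=o(B)$, $R^2=o(S)$ and $BH\le X$. If $g$ is not a prime power, then also $R^3=o(S)$.

For a rational $\eta$ of height at most $R$, let $T_\eta$ be the least power of $2$ which is at least $X/(M\hgt(\eta))$. Put
\[\psi_1(\xi)=\sum_{\hgt(\eta)\le R}\phi\Big(\frac{X(\xi-\eta)}{BT_\eta}\Big),\qquad\psi(\xi)=\psi_1(B\xi).\]
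The term of $\eta$ equals $1$ within distance $1/(S\hgt(\eta))$ of $\eta$, and vanishes beyond four times that distance. These supports are disjoint. Indeed, centres with denominators $q_1d_1$ and $q_2d_2$ are at least $1/(q_1q_2[d_1,d_2])$ apart, so we need $q_2[d_1,d_2]d_1^{-1/2}=o(S)$. This quantity is always at most $R^3$, and it is at most $R^2$ if $g$ is a prime power.

Call $\xi$ \emph{minor} if $\psi_1(\xi)\ne1$.

\begin{lemma}\label{lem:count}
If $\xi$ is minor and $d\mid H$, then $\sum_{0<|r|\le R}(r,B)^{1/2}\one_{\|rd\xi\|\le d/S}\lesssim d^{1/2}$.
\end{lemma}
\begin{proof}
The sum is $\lesssim R$, so assume $d\le R^2$. For $l\mid B$, let $V$ be the number of $1\le r\le R/l$ with $\|rld\xi\|\le d/S$. It suffices to show that $V\le(d/l)^{1/2}$, so suppose otherwise. The parallelogram $|r|\le R/l$, $|rld\xi-a|\le d/S$ has area $4Rd/(lS)=o(V)$. A symmetric convex set containing two independent lattice points contains $O(\text{area})$ lattice points. Hence the lattice points $(r,a)$ in the parallelogram are all multiples of one vector $(q,a)$, and
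\[q\le\frac R{lV},\qquad\Big|\xi-\frac a{qld}\Big|\le\frac1{qlSV}\le\frac1{Sq(ld)^{1/2}}.\]
But $\hgt(a/(qld))\le q(ld)^{1/2}\le R$, so $\xi$ is not minor.
\end{proof}

\begin{lemma}\label{lem:minor}
We have $|\mc{B}(f_{1-\psi})|^2\lesssim X^{2+\kappa}/R$.
\end{lemma}
\begin{proof}
\textbf{Step 1: Making the middle factor a trigonometric polynomial.}
Let $u,F,v$ be the factors of $f$ on $[1,B)$, $[B,BH)$ and $[BH,X)$, and extend $u$ with period $B$. Then
\[f_{1-\psi}(x)=u(x)\sum_iv(i)\,H\int_0^1\wh F(\xi)(1-\psi_1(\xi))\,e\big((\lfloor x/B\rfloor-iH)\xi\big)\,d\xi.\]
As $\psi_1$ is smooth at scale $1/H$, only $i=\lfloor x/(BH)\rfloor-i_0$ with $|i_0|\le X^\eps$ matter. Fix $i_0$. Write $H\int_0^1$ as an average over $0\le\tau<1/H$ of sums over $\xi\in(\tau+H^{-1}\Z)\cap[0,1)$, and fix $\tau$. Absorb the shift $i_0$ and the factor $e(-iH\tau)$ into $v$. Finally, expand $e(-\xi\{x/B\})$ in a Taylor series, putting the powers of $\{x/B\}$ into $u$ and the powers of $\xi$ into the coefficients. It now suffices to bound
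\[\Sigma=\sum_{m,n}\alpha_m\beta_n\,u(mn)F(mn/B)v(\lfloor mn/(BH)\rfloor).\]
Here $\|u\|_2^2\le B^\kappa$ and $\sum|v|^2\le(X/(BH))^{1+\kappa}$. Also $F$ now denotes $F(z)=\sum_\xi\gamma_\xi e(\xi z)$, where $\xi$ runs over the minor points of $(\tau+H^{-1}\Z)\cap[0,1)$ and $\Gamma=\sum|\gamma_\xi|^2\le H^\kappa$.

\textbf{Step 2: Removing the high and low digits.}
Split the range of $n$ into intervals $I$ of length $R$. Since $MR\ll BH$, for fixed $m$ and $I$ the factor $v$ is constant on each of $O(1)$ subintervals. Let $v^*(m,I)$ be its largest modulus. For fixed $n$, each argument of $v$ arises from $O(BH/L)$ values of $m$, so $\sum_{m,I}v^*(m,I)^2\ll(X/R)(X/(BH))^\kappa$. We complete the sums over subintervals, which costs a logarithm and twists $\beta_n$ by a linear phase independent of $m$ and $I$. Cauchy--Schwarz then gives
\[|\Sigma|^2\lesssim\frac XR\Big(\frac X{BH}\Big)^\kappa\sum_I\sum_{(m,g)=1}\frac1S\sum_sw\Big(\frac sS\Big)w\Big(\frac{m-sB}M\Big)\Big|\sum_{n\in I}\beta_nu(mn)F(mn/B)\Big|^2.\]
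Expand the square with variables $n$ and $n'=n+r$. By the divisor bound and Parseval's identity, the terms with $r=0$ contribute $\lesssim XB^\kappa\Gamma$ to the sum over $I,m,s$.

Write $\E_m$ for $M^{-1}\sum_mw(m/M)$ and $\E_s$ for $S^{-1}\sum_sw(s/S)$. Write $\E_n$ for $L^{-1}$ times the sum over $n$ with $n,n'\sim L$ and $(nn',g)=1$. For $r\ne0$, replace $m$ by $m+sB$, which leaves both factors $u$ unchanged. When $m$ is a unit, the pair $(mn,mn')$ modulo $B$ arises from at most $(r,B)$ pairs $(m,n)$ modulo $B$. Since $M,L\gg B$,
\[\E_n\E_m\one_{(m,g)=1}|u(mn)u(mn')|^2\ll(r,B)B^{2\kappa}.\]
A second application of Cauchy--Schwarz yields
\begin{equation}\label{eq:CS}
|\Sigma|^2\lesssim\frac{X^{2+\kappa}}{RH^\kappa}\Big(\Gamma+\sum_{0<|r|\le R}(r,B)^{1/2}\mc{E}(r)^{1/2}\Big),
\end{equation}
where
\[\mc{E}(r)=\E_n\E_m\Big|\E_sF\big(n(m/B+s)\big)\ol{F\big(n'(m/B+s)\big)}\Big|^2.\]

\textbf{Step 3: The fourth moment.}
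Expanding, $\mc{E}(r)$ is the sum over $\xi_1,\ldots,\xi_4$ of
\[\gamma_{\xi_1}\ol{\gamma_{\xi_2}\gamma_{\xi_3}}\gamma_{\xi_4}\ \E_n\,\E_me\Big(\frac{m(hn-h'n')}{BH}\Big)\,\E_se\big(s(n\xi_1-n'\xi_3)\big)\,\E_{s'}e\big(-s'(n\xi_2-n'\xi_4)\big),\]
where $h=H(\xi_1-\xi_2)$ and $h'=H(\xi_3-\xi_4)$ are integers. The average over $m$ vanishes unless
\begin{equation}\label{eq:dual}
hn-h'n'\equiv O(R)\pmod{BH}.
\end{equation}

Consider first the terms with $h\ne h'$. Put $a_y(h)=\sum_{\xi_1-\xi_2=h/H}\gamma_{\xi_1}\ol{\gamma_{\xi_2}}e(\xi_1y)$. For given $n,h,h'$ these terms are
\[\ll\E_{s,s'}\big(|a_{n(s-s')}(h)|^2+|a_{n'(s-s')}(h')|^2\big).\]
The function $|a_y(h)|$ has period $H$ in $y$, and $(n,H)=1$. So the first average is $O(RA(h))$, where $A(h)=\E_{y\bmod H}|a_y(h)|^2$. By Parseval's identity, $\sum_hA(h)=\Gamma^2$. For fixed $h$, condition \eqref{eq:dual} reads $(h-h')n'\equiv hr+O(R)$. This leaves $O(RL/B)$ values for the nonzero integer $(h-h')n'\ll HL$, and hence $\lesssim RL/B$ pairs $(n,h')$. The second average is treated symmetrically. So the terms with $h\ne h'$ contribute $\lesssim\Gamma^2R^2/B\ll\Gamma^2R^{-2}$.

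Now let $h=h'$. Then \eqref{eq:dual} forces $h\ll R/|r|$. Let $d\mid H$ be the denominator of $\xi_1-\xi_3=\xi_2-\xi_4$. The averages over $s,s'$ vanish unless
\[\|n(\xi_1-\xi_3)-r\xi_3\|\le1/S,\qquad\|n(\xi_2-\xi_4)-r\xi_4\|\le1/S.\]
These conditions imply $\|rd\xi_i\|\le d/S$ for all four $i$. They also confine $n$ to $O(1+d/S)$ classes modulo $d$, so they hold for a proportion $O(1/S+R/L+1/d)=O(R^{-2}+\one_{d\le S}/d)$ of $n$. The term $R^{-2}$ contributes $O(\Gamma^2R^{-2})$ for each $h$. For the other term we use $|\gamma_{\xi_1}\gamma_{\xi_2}\gamma_{\xi_3}\gamma_{\xi_4}|\le|\gamma_{\xi_1}\gamma_{\xi_4}|^2+|\gamma_{\xi_2}\gamma_{\xi_3}|^2$. Either pair of frequencies determines $h/H$ modulo $1/d$. Since $h/H\ll1/S\le1/d$, this leaves $O(1)$ values of $h$. Altogether
\[\mc{E}(r)^{1/2}\lesssim\frac\Gamma{(R|r|)^{1/2}}+\sum_{d|H}d^{-1/2}\sum_\xi|\gamma_\xi|^2\one_{\|rd\xi\|\le d/S}.\]
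By Lemma~\ref{lem:count}, the sum over $r$ in \eqref{eq:CS} is $\lesssim\Gamma$, and the lemma follows.
\end{proof}

\subsection{Type II sums: the remaining frequencies}
We begin with a general bilinear estimate.

\begin{lemma}\label{lem:bilinear}
Let $q,D,T\le X$ and $T\ge1$, with $(a,q)=(q,g)=1$ and $D$ dividing a power of $g$. Suppose that $U=\sum_{\chi\bmod D}U_\chi\chi$ and $V(x)=\int_{-T}^TV_\tau x^{i\tau}\,d\tau$, where
\[\sum|U_\chi|^2\le1,\qquad|U_\chi|\le D^{-1/4},\qquad\int|V_\tau|^2\,d\tau\le1,\qquad|V_\tau|\le T^{-1/4}.\]
Then $F(x)=e(ax/q)U(x)V(x)$ satisfies
\[|\mc{B}(F)|^2\lesssim\frac{X^2}q\bigg(\frac{qT}L+D^{-1/4}\Big(1+\frac{qDT}{L^2}\Big)^{1/2}\bigg)\bigg(\frac{qD}M+T^{-1/4}\Big(1+\frac{qDT}{M^2}\Big)^{1/2}\bigg).\]
\end{lemma}
\begin{proof}
The matrix $(e(ajj'/q))_{j,j'\bmod q}$ has norm $q^{1/2}$. So Cauchy--Schwarz in $(\chi,\tau)$ gives $|\mc{B}(F)|^2\le q\Sigma_1\Sigma_2$, where
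\begin{align*}
\Sigma_1&=\sum_\chi|U_\chi|^2\int w(\tau/T)\sum_{j\bmod q}\Big|\sum_{n\equiv j\ (q)}\beta_n\chi(n)n^{i\tau}\Big|^2d\tau,\\
\Sigma_2&=\int|V_\tau|^2\sum_\chi\sum_{j\bmod q}\Big|\sum_{m\equiv j\ (q)}\alpha_m\chi(m)m^{i\tau}\Big|^2d\tau.
\end{align*}
In $\Sigma_1$, the integral and the sum over $j$ leave the pairs $n,n+qs$ with $s\ll L/(qT)$. The diagonal is $\lesssim TL$. To the rest we apply Cauchy--Schwarz in $\chi$, using $\sum|U_\chi|^4\le D^{-1/2}$. This gives $\lesssim TD^{-1/4}(D\mc{N}_1)^{1/2}$, where $\mc{N}_1$ counts the solutions of $s_1n_2\equiv s_2n_1\pmod D$ with $s_1s_2\ne0$. Both products are $O(P_1)$, where $P_1=L^2/(qT)$. The divisor bound gives $\mc{N}_1\lesssim P_1(1+P_1/D)$, and so
\[\Sigma_1\lesssim TL+TD^{-1/4}P_1(1+D/P_1)^{1/2}.\]
In $\Sigma_2$, the sums over $\chi$ and $j$ leave the pairs $m,m+qDs$. The diagonal is $\lesssim DM$. Cauchy--Schwarz in $\tau$, with the weight $w(\tau/T)$, bounds the rest by $\lesssim DT^{-1/4}(T\mc{N}_2)^{1/2}$. Here $\mc{N}_2$ counts the solutions of $s_1m_2-s_2m_1\ll P_2/T$ with $s_1s_2\ne0$, where $P_2=M^2/(qD)$. Thus $\mc{N}_2\lesssim P_2(1+P_2/T)$ and
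\[\Sigma_2\lesssim DM+DT^{-1/4}P_2(1+T/P_2)^{1/2}.\]
Multiplying the two bounds proves the lemma.
\end{proof}

\begin{lemma}\label{lem:major}
We have $|\mc{B}(f_{\psi-\psi_0})|^2\lesssim X^2(X^\kappa/R+X^{-c_0/24})$.
\end{lemma}
\begin{proof}
\textbf{Step 1: Dyadic decomposition.}
Let $\phi_1(\beta)=\phi(X\beta)$, and let $\phi_T(\beta)=\phi(X\beta/T)-\phi(2X\beta/T)$ for $T=2,4,8,\ldots$. If $\zeta$ has type $(q,D)$, then $\hgt(B\zeta)=qd^{1/2}$ with $d=D/(D,B)$. Each $\zeta\in\mc{Z}_0$ has $\hgt(B\zeta)\le R$ and $T_{B\zeta}\ge Q_0$. So $\psi-\psi_0$ is a sum of $\lesssim1$ multipliers $\psi'(\xi)=\sum_{\zeta\in\mc{Z}}\phi_T(\xi-\zeta)$. Here $D$ and $T$ are fixed, $\mc{Z}$ consists of all fractions of type $(q,D)$ with $q$ in some subset of $[Q,2Q)$, and
\begin{equation}\label{eq:ranges}
Qd^{1/2}\le R,\qquad D\mid Bd,\qquad T\ll\frac L{Qd^{1/2}},\qquad QDT\gg X^{c_0}.
\end{equation}
We fix one such $\psi'$, and regard $\mc{Z}$ as a subset of $\mathbf{Q}/\Z$.

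\textbf{Step 2: Cutting $f$ into four factors.}
Let $Y_0$ and $Y_2$ be the largest powers of $G$ not exceeding $D^{1/2}$ and $X/T$ respectively. Then $Y_0\mid B$, so $D'=[D,Y_0]$ satisfies $D'\le\min(D^{3/2},Bd)$. Let $Y_1$ be the least power of $G$ which is at least $Q^2D'$. Since $Q^2D'T\ll RBL=o(X)$, we have $Y_0\le Y_1\le Y_2$. Cut $f$ at these points into factors $F_0,F_1,F_2,F_3$.

On the support of $\phi_T$ we have $|\beta|Y_2\le2$, so we may expand the first three factors of $\wh f(\zeta+\beta)$ in Taylor series in $\beta Y_2$. This replaces $F_0,F_1,F_2$ by functions of no greater modulus, and multiplies $\phi_T$ by a power of $\beta Y_2$. The factorial denominators make the resulting bounds summable. Keeping the same names, it suffices to treat
\[\sum_{\zeta\in\mc{Z}}\wh F_0(\zeta)\wh F_1(Y_0\zeta)\wh F_2(Y_1\zeta)e(\zeta x)\cdot X\int\wh F_3(Y_2(\zeta+\beta))\phi_T(\beta)e(\beta x)\,d\beta.\]
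Divide $\mc{Z}$ into classes $\cl$ according to $Y_1\zeta$ modulo $1$. The elements of a class have the form $a/q+a'/D$ for one reduced fraction $a/q$. So the last display is
\begin{equation}\label{eq:classes}
\sum_\cl\wh F_2(Y_1\cl)\,e(ax/q)\,U_\cl(x)V_\cl(x),
\end{equation}
where
\[U_\cl(x)=\sum_{\zeta\in\cl}\wh F_0(\zeta)\wh F_1(Y_0\zeta)e((\zeta-a/q)x),\qquad V_\cl(x)=\sum_yF_3(y)e(-Y_2\zeta y)\Phi(x/Y_2-y).\]
In the second formula $\zeta\in\cl$ is arbitrary, and $\Phi(z)=\int\phi_T(\beta/Y_2)e(\beta z)\,d\beta$.

\textbf{Step 3: Multiplicative expansions.}
By Lemma~\ref{lem:mellin}, $V_\cl/\|F_3\|_2$ satisfies the hypotheses of Lemma~\ref{lem:bilinear}, with $X^\eps T$ in place of $T$, up to a factor $X^{O(\eps)}$ and a negligible error. We claim that $U_\cl/w_\cl$, restricted to units, satisfies them up to a constant, where
\[w_\cl^2=\|F_0\|_2^2\sum_{\zeta'\in Y_0\cl}|\wh F_1(\zeta')|^2.\]
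To see this, define a function of period $Y_0D$ and norm $w_\cl$ by
\[\widetilde U(y_0+Y_0y_1)=F_0(y_0)e(-ay_0/q)\sum_{\zeta'\in Y_0\cl}\wh F_1(\zeta')e((\zeta'-Y_0a/q)y_1)\qquad(0\le y_0<Y_0).\]
Comparing Fourier coefficients gives $U_\cl=P\widetilde U$, where $P$ is the orthogonal projection onto the frequencies of type $(1,D)$. Hence $\|U_\cl\|_2\le w_\cl$. On functions of period $D$ we have $P=\prod_p(1-E_p)$, where $p$ runs over the primes with $gp\mid D$ and $E_p$ averages over shifts by multiples of $D/p$. For a character $\chi$ modulo $D$, $E_p\chi$ is $\chi$ if $\chi$ is induced from $D/p$, and is $0$ otherwise. So either $P\chi=0$, or $P\chi=\chi$ and the conductor $D^*$ satisfies $D\mid gD^*$. In the latter case Lemma~\ref{lem:char} gives $\langle U_\cl,\chi\rangle=\langle\widetilde U,\chi\rangle\ll D^{-1/4}w_\cl$. Since $\varphi(D)\gg D$, the claim follows.

\textbf{Step 4: Summing over classes.}
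The sets $Y_0\cl$ are disjoint and their union is $Y_0/(4Q^2D')$-separated. So \eqref{eq:sieve} gives $\sum_\cl w_\cl^2\ll Y_1^\kappa$. The points $Y_1\cl$ are $1/(4Q^2d_1)$-separated, where $d_1=D/(D,Y_1)$. Choose a power $Y'\le Y_2/Y_1$ of $G$ with $Y'\asymp\min(Q^2d_1,Y_2/Y_1)$. Fix the digits of the argument of $F_2$ from $Y'$ upwards, apply \eqref{eq:sieve}, and average by Minkowski's inequality. With $Z=Q^2d_1Y_1T$, this gives $\sum_\cl|\wh F_2(Y_1\cl)|^2\ll(1+Z/X)Y'^\kappa$. Therefore
\begin{equation}\label{eq:classsum}
\Big(\sum_\cl|\wh F_2(Y_1\cl)|\,w_\cl\|F_3\|_2\Big)^2\ll(1+Z/X)\min(X,Z)^\kappa.
\end{equation}
We always have $Z\ll Q^4D^{5/2}T$. If $g$ is a prime power, then $D'=D$ and $d_1=1$, so $Z\ll Q^4DT$. Otherwise we use $Y_1d_1=[Y_1,D]\le\max(Y_1,B)d\ll Q^2Bd^2$, which gives $Z\ll R^3BL\lesssim X$. In both cases \eqref{eq:ranges} yields
\[\theta:=\frac{1+Z/X}Q\lesssim\frac1Q+\frac{Q^3DT}X\lesssim\frac1Q+\frac{Q^2d^{1/2}}S\ll1.\]

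\textbf{Step 5: Collecting the bounds.}
By \eqref{eq:ranges} we have $QDT/M^2\ll1$ and $D^{-1/4}(QDT/L^2)^{1/2}\ll B^{1/4}L^{-1/2}\ll1/R$. So Lemma~\ref{lem:bilinear}, \eqref{eq:classes} and \eqref{eq:classsum} give
\[|\mc{B}(f_{\psi'})|^2\lesssim X^2\min(X,Z)^\kappa\cdot\theta\Big(\frac{QT}L+D^{-1/4}+\frac1R\Big)\Big(\frac{QD}M+T^{-1/4}\Big).\]
The last bracket is $O(1)$, so the term $1/R$ contributes $\lesssim1/R$ to the product of the last three factors. Note that $SL^{1/4}\gg X^{7/24}\ge R^{7/2}$ and $Q^4DT/X\lesssim R$. The other four products satisfy
\begin{align*}
\theta\,\frac{QT}L\cdot\frac{QD}M&\ll\theta\,\frac{Qd^{1/2}}S\lesssim\frac RS+\frac{R^3}{S^2}\ll\frac1R,\\
\theta\,D^{-1/4}\frac{QD}M&\lesssim B^{-1/4}\frac{Qd^{3/4}}S\ll\frac1R,\\
\theta\,\frac{QT}L\,T^{-1/4}&\ll\theta\Big(\frac QL\Big)^{1/4}\lesssim L^{-1/4}+\frac{R^{9/4}}{SL^{1/4}}\ll\frac1R,\\
\theta\,(DT)^{-1/4}&\lesssim(Q^4DT)^{-1/4}+\Big(\frac{Q^4DT}X\Big)^{3/4}X^{-1/4}\lesssim(Q^4DT)^{-1/4}+\frac1R.
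\end{align*}
Finally $Z^\kappa(Q^4DT)^{-1/4}\ll(Q^4DT)^{5/24-1/4}\ll X^{-c_0/24}$.
\end{proof}

Since $R=X^\rho$ with $\rho>\kappa$, Lemmas~\ref{lem:minor} and~\ref{lem:major} save a power of $X$ in $\mc{B}(f_{1-\psi_0})$, with an exponent independent of $J$. This completes the proof of Proposition~\ref{prop:key}.

\appendix
\section{Two bilinear character sum estimates}

\begin{lemma}\label{lem:char}
Let $D$ be a multiple of $g$ dividing a power of $g$, and let $Y_0\asymp D^{1/2}$ be a power of $g$. Let $\chi$ be a character modulo $D$ whose conductor $D^*$ satisfies $D\mid gD^*$. For any $u_0$ on $[0,Y_0)$ and $u_1$ on $\Z/D\Z$,
\[\E_{y_0,y_1}u_0(y_0)u_1(y_1)\chi(y_0+Y_0y_1)\ll D^{-1/4}\|u_0\|_2\|u_1\|_2.\]
\end{lemma}
\begin{proof}
We may assume that $g\mid Y_0$, as otherwise $D\ll1$. By Cauchy--Schwarz in $y_1$, it suffices to show for each $y_0$ that
\[\E_{y_0'}\big|\E_{y_1}\chi(y_0+Y_0y_1)\ol\chi(y_0'+Y_0y_1)\big|\ll D^{-1/2}.\]
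Only $y_0,y_0'$ coprime to $g$ contribute. The ratio of the two arguments is $1+(y_0-y_0')(y_0'+Y_0y_1)^{-1}$. As $y_1$ varies, it is uniformly distributed on a class of units modulo $l=((y_0-y_0')(Y_0,D),D)$. So the inner average vanishes unless $D^*\mid l$. This forces $D\mid gY_0(y_0-y_0')$, which leaves $O(1)$ values of $y_0'$.
\end{proof}

\begin{lemma}\label{lem:mellin}
Let $V=V_\cl$ be as in \eqref{eq:classes}. For $ML\le x\le4ML$ we have $V(x)=\int_{|\tau|\le X^\eps T}V_\tau x^{i\tau}\,d\tau$ up to a negligible error, where
\[\int|V_\tau|^2\,d\tau\ll\|F_3\|_2^2,\qquad|V_\tau|\ll X^{O(\eps)}T^{-1/4}\|F_3\|_2.\]
\end{lemma}
\begin{proof}
Write $V(x)=\sum_yF(y)\Phi(x/Y_2-y)$ and normalize so that $\|F\|_2=1$. The function $F$ is a product over base-$G$ digits, supported on $X/Y_2\asymp T$ consecutive integers of size $\asymp tT$. The function $\Phi$ is Schwartz, uniformly in our parameters. Let $w_0$ be smooth, equal to $1$ on $[1,4]$ and supported on $[1/2,8]$, and put
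\[V_\tau=\frac1{2\pi}\int w_0\Big(\frac x{ML}\Big)V(x)x^{-1-i\tau}\,dx.\]
Since $\int|V|^2\ll X$, we have $|V_\tau|\ll1$, and Plancherel's theorem gives $\int|V_\tau|^2\,d\tau\ll1$. Integration by parts shows that the range $|\tau|>X^\eps T$ is negligible.

It remains to prove the pointwise bound when $T\ge X^{10\eps}$. The Fourier transform of $V$ is then supported on frequencies of size $\asymp T/X$, so $V_\tau$ is negligible for $|\tau|\le X^{-\eps}T$. For the remaining $\tau$, substitute $x=Y_2(y+z)$ and remove the smooth weight by Mellin inversion. It suffices to bound $\E_yF(y)(y+z)^{-i\tau'}$ for $|z|,|\tau'-\tau|\le X^\eps$.

Take a power $T_0\asymp T^{1/2}X^{-\eps}$ of $G$, and write $y=y_0+T_0y_1$ with $0\le y_0<T_0$. Then $F$ factors as a function of $y_0$ times a function of $y_1$. By Cauchy--Schwarz, the square of our average is at most
\[\max_{y_0}\E_{y_0'}\bigg|\E_{y_1}\exp\Big(i\tau'\log\frac{y_0'+z+T_0y_1}{y_0+z+T_0y_1}\Big)\bigg|.\]
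For $y_0'\ne y_0$ the phase has a monotone derivative of size $\asymp|\tau'|T_0|y_0-y_0'|/(tT)^2=o(1)$. By the Kusmin--Landau inequality, the inner average is $\ll X^{O(\eps)}/|y_0-y_0'|$. The display is therefore $\ll X^{O(\eps)}T^{-1/2}$.
\end{proof}

\end{document}
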